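\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{latexsym}
\usepackage{theorem}

\newenvironment{proof}{\par \noindent{\bf Proof: }}{\hspace{\stretch{1}} $\Box$ \par \mbox{}}
\newcommand{\noproof}{\hspace{\stretch{1}} $\Box$}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
{\theorembodyfont{\rmfamily}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
}

\newcommand{\Hom}{\mathop{\rm Hom}\nolimits}
\newcommand{\cd}{\mathop{\rm cd}\nolimits}
\newcommand{\sgn}{\mathop{\rm sign}\nolimits}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\fr}{\mathrm{fr}}

\title{Rational Poincar\'e Duality Groups with Fractional Quinn Index}
\author{Claude}
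\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Abstract}
For every odd integer $d>1$ and every sufficiently large $n$, we construct a group with finite classifying space that satisfies $n$-dimensional Poincar\'e duality over $\Q$ and whose Quinn index, measured by a map to the $n$-torus, is $1/d$. Each subgroup of finite index has the same Quinn index.

It follows that none of these subgroups is the fundamental group of a closed manifold, or of a closed triangulated rational homology manifold, with rationally acyclic universal cover. For these two classes of spaces, the rational form of Wall's realisation problem, raised by Davis, therefore has a negative answer for torsion-free groups, even virtually.

\section{Introduction}

{\em Wall's problem} asks whether a finitely presented group satisfying Poincar\'e duality is the fundamental group of a closed aspherical manifold. A four-dimensional counterexample has recently appeared in \cite{OAI}. In high dimensions, once the relevant assembly maps are isomorphisms, the main remaining obstacle is the index introduced by Quinn in \cite{Quinn}, a number that equals $1$ for manifolds. Homology manifolds with other indices are constructed in \cite{BFMW}, but no aspherical example is known; see \cite{BLW}.

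In \cite{Dav2}, Davis posed the analogous problem for torsion-free groups satisfying duality over a ring $R$, with $R$-homology manifolds in place of manifolds. Fowler \cite{Fow2} showed that for $R=\Q$ one cannot insist on an aspherical model, because the group may fail a finiteness condition over $\Z$. The natural request is then for a model whose universal cover is rationally acyclic. For lattices with odd torsion there are obstructions to this too \cite{Fow1}, but they disappear in a torsion-free subgroup of finite index. In the positive direction, Avramidi \cite{Avr} has shown that rationally acyclic manifolds are far easier to build than contractible ones. As far as we know, no torsion-free example has been given that lacks a triangulated rational homology manifold model.

In this article we give such examples, with finite classifying spaces. The obstruction is the Quinn index itself. If a rational Poincar\'e duality group has a model that is a manifold or a triangulated rational homology manifold, its index is a positive integer. Our main result, theorem \ref{main}, produces groups of index $1/d$ for every odd $d>1$, in all sufficiently large dimensions, and this value is unchanged on passing to a subgroup of finite index. Even denominators cannot occur when the $L$-theory assembly map is surjective.

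There are two limits to the result. The groups do not satisfy duality over $\Z$, so the integral problem in high dimensions is not settled here. Nor do we exclude models that are wild rational homology manifolds, neither triangulable nor locally Euclidean.

The proof applies the reflection trick of \cite{Dav1} to a rational Poincar\'e pair whose boundary is a manifold that is not null-homologous over $\Z$. The combination of equivariant Moore spaces, rational surgery and reflection comes from \cite{Avr}. We feed into it a torsion homology class lying above the rational cohomological dimension of a group, using the examples of Bestvina and Mess \cite{BM}. The class is chosen to vanish in periodic $K$-theory, so that it does not obstruct surgery. Homology that is invisible to $K$-theory was used in surgery theory by Dranishnikov, Ferry and Weinberger \cite{DFW}, and torsion classes of Coxeter groups that survive in covers were used by Marcinkowski \cite{Mar}.

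\section{Rational Duality}

All local coefficient systems in this article are systems of rational vector spaces. A group is of {\em type $F$} if it has a finite classifying complex; such a group is torsion-free.

\begin{definition}
Let $(Y,N)$ be a pair of finite complexes, up to homotopy, and let $\mu \in H_n(Y,N;\Q )$. We call $(Y,N)$ an $n$-dimensional {\em rational Poincar\'e pair}, with fundamental class $\mu$, if the cap products
\[ \cap \mu \colon H^i(Y;A)\rightarrow H_{n-i}(Y,N;A), \qquad
\cap \partial \mu \colon H^i(N;A)\rightarrow H_{n-1-i}(N;A) \]
are isomorphisms for every local system $A$ on $Y$. If $N$ is empty, we call $Y$ a {\em rational Poincar\'e complex}.
\end{definition}

By the Mayer-Vietoris sequence, gluing two such pairs along a common boundary, on which their boundary classes are opposite, gives a rational Poincar\'e complex.

\begin{definition}
A {\em rational $PD_n$-group} is a group $\Gamma$ of type $F$ such that $B\Gamma$ is an $n$-dimensional rational Poincar\'e complex.
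\end{definition}

Orientability is thus part of the definition, and $H_n(\Gamma ;\Q )\cong \Q$.

\begin{definition}
A {\em closed rational manifold} is either a closed topological manifold, or a compact polyhedron with the same rational local homology groups as a Euclidean space.

A {\em rational model} of a group $\Gamma$ is a closed connected oriented rational manifold $X$, with a map $c\colon X\rightarrow B\Gamma$ such that the induced $\Gamma$-cover of $X$ is rationally acyclic.
\end{definition}

The map $c$ induces isomorphisms on homology with coefficients in any $\Q \Gamma$-module. In particular, a rational model of a rational $PD_n$-group has dimension $n$.

\begin{example} \label{pione}
Let $\Gamma$ be a rational $PD_n$-group. Let $X$ be a closed rational manifold with fundamental group $\Gamma$ and rationally acyclic universal cover $\widetilde{X}$. As $\widetilde{X}$ is orientable, $H_c^\ast (\widetilde{X};\Q )= H^\ast (\Gamma ;\Q \Gamma )$ is concentrated in degree $\dim X$. So $\dim X=n$. Since $H_n(X;\Q )\neq 0$, the space $X$ is orientable, and is a rational model of $\Gamma$.
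\end{example}

Let $k$ be $\Q$ or $\R$. We write $L_n(kG)$ for the $L$-groups of finite free chain complexes over the group ring $kG$. Since $2$ is invertible, the symmetric and quadratic groups agree and are four-periodic.

A rational Poincar\'e complex $(Y,\mu )$ with a map $f\colon Y\rightarrow BG$ has a {\em symmetric signature} $\sigma (Y,\mu ,f)\in L_n(kG)$; see \cite{Ran2}. It is natural in $G$, and invariant under Poincar\'e bordism over $BG$. It is also invariant under maps over $BG$ that preserve fundamental classes and induce isomorphisms on homology with coefficients in $kG$. When $k=\R$, multiplication by $\sqrt{|q|}$ on the chain complex shows that
\begin{equation} \label{scale}
\sigma (Y,q\mu ,f) = \sgn (q)\, \sigma (Y,\mu ,f), \qquad q\in \Q \backslash \{ 0\} .
\end{equation}

Let $\LL (k)$ be the periodic $L$-theory spectrum of $k$. We need the following standard facts. The first is in section 16 of \cite{Ran3} (see also \cite{LM}), and the other two are in \cite{TW} (see also \cite{LN}).

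\begin{theorem} \label{facts}
\mbox{}
\begin{itemize}

\item The symmetric signature of smooth closed oriented manifolds factors as
\[ \Omega_n^{SO}(BG)\rightarrow H_n(BG;\LL (k)) \rightarrow L_n(kG), \]
where the first map is a natural transformation of homology theories, and the second is the assembly map.

\item We have $\LL (\Q )[\frac{1}{2}] \simeq \LL (\R )[\frac{1}{2}] \simeq KO[\frac{1}{2}]$.

\item The localisation $\LL (\R )_{(2)}$ is a product of Eilenberg-MacLane spectra.

\end{itemize}
\noproof
\end{theorem}

\section{The Index}

Let $T^n = B\Z^n$ be the torus. For $J\subseteq \{ 1,\ldots ,n\}$, write $T^J$ for the corresponding coordinate subtorus. The reduced projective class groups and negative $K$-groups of the rings $\R [\Z^j]$ vanish, so the Laurent splitting theorem of \cite{Ran1} gives
\[ L_n(\R [\Z^n]) = \bigoplus_J L_{n-|J|}(\R ), \]
where the summand indexed by $J$ is included by taking the product with $T^J$. Projection onto the summand $L_0(\R )=\Z$ is a homomorphism
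\[ s\colon L_n(\R [\Z^n])\rightarrow \Z . \]
It has value $1$ on the symmetric signature of $T^n$, and vanishes on classes induced from proper coordinate subtori. In this section, all symmetric signatures have real coefficients.

The torus splits stably as a wedge of spheres, one for each $J$. Hence, for any homology theory $h_\ast$, the map $h_n(T^n)\rightarrow h_0(+)$ given by the top cell is surjective, and its kernel is the sum of the images of the groups $h_n(T^J)$ with $J$ proper.

\begin{lemma} \label{degree}
Let $X$ be a closed oriented rational manifold of dimension $n$, and let $f\colon X\rightarrow T^n$ be a map. Then $s(\sigma (X,[X],f)) = \deg f$.
\end{lemma}

\begin{proof}
Oriented bordism of topological manifolds is a homology theory \cite{FQ}, and so is oriented bordism of polyhedral rational homology manifolds \cite{BRS}. In each case $h_0(+)=\Z$.

The two sides of the formula define homomorphisms $h_n(T^n)\rightarrow \Z$. Both vanish on classes from proper coordinate subtori, and both have value $1$ on the identity map of $T^n$. By the above remark, they agree.
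\end{proof}

\begin{definition}
Let $\Gamma$ be a rational $PD_n$-group, and let $z$ generate the image of $H_n(\Gamma ;\Z )$ in $H_n(\Gamma ;\Q )$. Let $f\colon B\Gamma \rightarrow T^n$ be a map with $f_\ast z = \delta [T^n]$, where $\delta \neq 0$. We define the {\em Quinn index}
\[ \iota (\Gamma ,f) = \frac{s(\sigma (B\Gamma ,z,f))}{\delta} \in \Q . \]
\end{definition}

Changing the sign of $z$ does not affect this number. If $B\Gamma$ is homotopy-equivalent to a closed $ANR$ homology manifold, it is the index of \cite{Quinn}; see section 25 of \cite{Ran3}. We mention this only to explain the name.

\begin{proposition} \label{integer}
If $\Gamma$ has a rational model, then $\iota (\Gamma ,f)$ is a positive integer.
\end{proposition}

\begin{proof}
Let $c\colon X\rightarrow B\Gamma$ be the model. The fundamental class of $X$ is integral, so $c_\ast [X]=qz$ for a non-zero integer $q$. By lemma \ref{degree} and equation (\ref{scale}),
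\[ q\delta = s(\sigma (X,[X],fc)) = s(\sigma (B\Gamma ,qz,f)) = \sgn (q)\, s(\sigma (B\Gamma ,z,f)). \]
Thus $\iota (\Gamma ,f)=|q|$.
\end{proof}

Our next result is not needed for the construction, but accounts for the restriction to odd denominators.

\begin{proposition}
Suppose the assembly map $H_n(B\Gamma ;\LL (\R ))\rightarrow L_n(\R \Gamma )$ is surjective. Then $\iota (\Gamma ,f)$ is independent of $f$, and has odd denominator.
\end{proposition}

\begin{proof}
By theorem \ref{facts}, there is a map $u\colon \LL (\R )\rightarrow H\Z_{(2)}$ inducing the signature on $\pi_0$. On $H_n(T^n;\LL (\R ))$, the map $u_\ast$ to $H_n(T^n;\Z_{(2)})=\Z_{(2)}$ agrees with assembly followed by $s$, by the argument of lemma \ref{degree}.

Choose a class $x$ that assembles to the symmetric signature of $(B\Gamma ,z)$. Modulo torsion, $u_\ast x=rz$ for some $r\in \Z_{(2)}$. By naturality, $\iota (\Gamma ,f)=r$ for every $f$.
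\end{proof}

\section{Thickenings}

The results of this section and the next adapt the construction in \cite{Avr}, where the group is a duality group. Here we replace the dualising module by a chain complex. For a chain complex $V$, we write $V[r]_j = V_{j-r}$.

\begin{lemma} \label{moore}
Let $\Pi$ be a group, and let $V$ be a chain complex of $\Q \Pi$-modules concentrated in positive degrees. Then there is a simply connected $CW$-complex $F$, with a cellular $\Pi$-action fixing a basepoint, and an equivariant quasi-isomorphism
\[ \widetilde{C}_\ast (F;\Q )\rightarrow V[1]. \]
\end{lemma}

\begin{proof}
Let $E$ be the realisation of the simplicial vector space corresponding to $V$ under the Dold-Kan equivalence. It is a connected pointed $\Pi$-complex with $\pi_\ast E=H_\ast (V)$. Evaluating formal linear combinations of simplices defines an equivariant chain map $\varepsilon \colon \widetilde{C}_\ast (E;\Q )\rightarrow V$, which on homology is left inverse to the Hurewicz map.

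Let $\theta \colon E\rightarrow E$ be multiplication by $2$, so $\varepsilon \theta_\ast =2\varepsilon$. The Pontryagin ring $H_\ast (E;\Q )$ is the free graded commutative algebra on $H_\ast (V)$, and $\theta$ acts on words of length $j$ as multiplication by $2^j$.

Use the suspension coordinate to add maps, and put
\[ g_j = \Sigma \theta - 2^j\cdot 1 \colon \Sigma E\rightarrow \Sigma E, \qquad j\geq 2. \]
These maps are pointed, cellular and equivariant. On cellular chains, we have the exact equality $\varepsilon (g_j)_\ast = (2-2^j)\varepsilon$.

Let $F$ be the reduced mapping telescope of $g_2,g_3,\ldots$. It is simply connected. Suitable non-zero multiples of $\varepsilon$ on the successive copies of $\Sigma E$, extended by zero on the cylinder cells, define an equivariant chain map $\widetilde{C}_\ast (F;\Q )\rightarrow V[1]$. On homology, $g_j$ preserves word length, kills the words of length $j$, and is invertible on those of length one. So our chain map is a quasi-isomorphism.
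\end{proof}

For a group $\Pi$ of type $F$, the rational cohomological dimension $\cd_\Q \Pi$ is the largest $i$ with $H^i(\Pi ;\Q \Pi )\neq 0$. We regard a map $X\rightarrow B$ as a pair $(B,X)$ by means of its mapping cylinder.

\begin{proposition} \label{thick}
Let $B$ be a finite aspherical complex with fundamental group $\Pi$, and suppose $\cd_\Q \Pi \leq n-3$. Then there is a fibre bundle $p\colon X\rightarrow B$, with simply connected fibre and a section, and a class $\mu \in H_n(B,X;\Q )$, such that:

\begin{itemize}

\item The chain complex $C_\ast (X;\Q \Pi )$ is homotopy-equivalent to a finite free complex.

\item The pair $(B,X)$ and the space $X$ satisfy Poincar\'e duality with respect to $\mu$ and $\partial \mu$, with coefficients in every $\Q \Pi$-module.

\end{itemize}

In particular, the symmetric signature of $X$ in $L_{n-1}(\Q \Pi )$ is defined, and is zero.
\end{proposition}

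\begin{proof}
Let $C=C_\ast (\widetilde{B};\Q )$. Let $D=\Hom_{\Q \Pi }(C,\Q \Pi )$ be the dual complex, made into a complex of left modules by the standard involution. Thus $H_{-i}(D)=H^i(\Pi ;\Q \Pi )$. The homology of $D[n-2]$ lies in positive degrees, so this complex has a quasi-isomorphic subcomplex $V$ concentrated in positive degrees.

Take $F$ as in lemma \ref{moore}, and set $X=\widetilde{B}\times_\Pi F$. The basepoint of $F$ gives a section. We have
\[ C_\ast (X;\Q \Pi ) = C\oplus (C\otimes \widetilde{C}_\ast (F;\Q )). \]
This complex is free, bounded below, and quasi-isomorphic to $C\oplus D[n-1]$, which proves the first assertion.

For any $\Q \Pi$-module $A$, we obtain isomorphisms
\[ H_j(B,X;A)\cong H_{j-1}(\Pi ;A\otimes \widetilde{C}_\ast (F;\Q )) \cong H_{j-n}(\Pi ;A\otimes D), \]
compatible up to sign with cap products by classes from $B$. In particular,
\[ H_n(B,X;\Q )\cong H_0(C\otimes_\Pi D) = H_0(\Hom_{\Q \Pi }(C,C)). \]
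Let $\mu$ correspond to the identity map of $C$. It is represented by the cycle $\sum \pm e\otimes e^\ast$, where $e$ runs over a basis of $C$.

Since $A\otimes D$ is a bounded complex of free modules, the augmentation of $C$ identifies $H_\ast (\Pi ;A\otimes D)$ with $H_\ast (A\otimes_\Pi D)$. Under this identification, cap product with $\mu$ sends a cochain $\varphi$ to $\sum \pm \varphi (e)\otimes e^\ast$. This is the canonical isomorphism $\Hom_{\Q \Pi }(C,A)\cong A\otimes_\Pi D$. Hence
\[ \cap \mu \colon C^{n-\ast }(B;\Q \Pi )\rightarrow C_\ast (B,X;\Q \Pi ) \]
is a chain equivalence.

Up to sign and chain homotopy, the other cap product, $C^{n-\ast }(B,X;\Q \Pi )\rightarrow C_\ast (B;\Q \Pi )$, is the dual of this map. All of the complexes are homotopy-equivalent to finite free ones, so it too is a chain equivalence. Duality for $X$ follows from the five lemma. Finally, the pair $(B,X)$ provides an algebraic null-bordism of the symmetric complex of $X$.
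\end{proof}

\section{Surgery}

We now replace the space $X$ by a manifold, while prescribing its class in the framed bordism group of $B$. Surgery with rational coefficients is developed in \cite{And}. We give the argument in the case required, since our target is not a finite complex.

\begin{theorem} \label{surgery}
Let $B$ be a finite aspherical complex with fundamental group $\Pi$. Let $m\geq 3$, and suppose $\cd_\Q \Pi \leq 2m-2$. Let $\alpha \in \Omega^\fr_{2m}(B)$ have zero symmetric signature in $L_{2m}(\Q \Pi )$.

Then $\alpha$ is represented by a closed connected stably framed manifold $N$, and a map $N\rightarrow B$ inducing an isomorphism of fundamental groups, such that $(B,N)$ is a rational Poincar\'e pair whose fundamental class has boundary $[N]$.
\end{theorem}

\begin{proof}
Apply proposition \ref{thick} with $n=2m+1$, and let $\tau$ be the section. Rationally, framed bordism is ordinary homology. So some $\beta \in \Omega^\fr_{2m}(X)$ has rational fundamental class a positive multiple of $\partial \mu$. Rescale $\mu$ to make the multiple equal to one.

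Since $H_{2m}(B;\Q )=0$, the class $\beta -\tau_\ast p_\ast \beta +\tau_\ast \alpha$ has the same rational fundamental class, and its image under $p_\ast$ is $\alpha$. Represent it by a map $h\colon M\rightarrow X$. We modify $h$ by framed surgeries, which do not change its bordism class. By theorem 1.1 of \cite{Wall}, an element of $\pi_{i+1}(h)$, where $i\leq m$, determines a regular homotopy class of framed immersions of $S^i$ in $M$, and we can do surgery on it if this class contains an embedding. This is always so when $i<m$.

As $\Pi$ is finitely presented, we can first make $M$ connected and $h$ an isomorphism on fundamental groups. By duality, $h$ is split surjective on homology with coefficients in $\Q \Pi$. Write $K_i=H_{i+1}(h;\Q \Pi )$ for the kernel in degree $i$. Then $K_0=K_1=0$.

Suppose $K_j=0$ for $j<i$. Then $K_i$ is finitely generated, being the lowest homology module of a complex equivalent to a finite free one. The rational Hurewicz theorem, applied to universal covers, gives $K_i\cong \pi_{i+1}(h)\otimes \Q$. If $i<m$, finitely many surgeries therefore kill $K_i$ without affecting the lower kernels. So we may assume $K_i=0$ for all $i<m$.

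By duality, only $K_m$ remains. It is stably free, and its intersection form $\lambda$ is non-singular. The symmetric complex of $M$ is the sum of this form and the symmetric complex of $X$; see \cite{Ran2}. The symmetric signature of $M$ vanishes by hypothesis, and that of $X$ by proposition \ref{thick}. Thus $\lambda$ represents zero in $L_{2m}(\Q \Pi )$. After taking connected sums with copies of $S^m\times S^m$, we have a hyperbolic basis $x_1,\ldots ,x_r,y_1,\ldots ,y_r$ of $K_m$.

Multiplying each $x_i$ by a positive integer, and dividing $y_i$ by the same integer, we can represent the $x_i$ by elements of $\pi_{m+1}(h)$, and so by framed immersed spheres. Their intersection numbers vanish in $\Q \Pi$, and hence in $\Z \Pi$. Let
\[ \nu (x_i)\in \Z \Pi /\{ a-(-1)^m\overline{a} \} \]
be the self-intersection invariant. The identities in theorem 5.2 of \cite{Wall} show that $2\nu (x_i)$ is the image of $\lambda (x_i,x_i)$, and that $\nu (2x_i)=2\nu (x_i)+\lambda (x_i,x_i)$. So $\nu (2x_i)=0$. Doubling the $x_i$, we can therefore represent them by disjoint framed embeddings.

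Do surgery on these spheres, with trace $W$ and result $N$. The fundamental group is unchanged, as $m\geq 3$. With coefficients in $\Q \Pi$, the only non-zero homology of $(X,W)$ is
\[ H_{m+1}(X,W)=K_m/\langle x_1,\ldots ,x_r\rangle , \]
and the only non-zero homology of $(W,N)$ is $H_m(W,N)=(\Q \Pi )^r$. The boundary map between them is given by intersection with the $x_i$, and so is an isomorphism. Hence $H_\ast (X,N;\Q \Pi )=0$.

It follows that $(B,N)\rightarrow (B,X)$ is a chain equivalence over $\Q \Pi$. The class corresponding to $\mu$ is the required fundamental class.
\end{proof}

\section{Examples}

The image of $[N]$ in $H_{2m}(B;\Z )$ in theorem \ref{surgery} is a torsion class. We now find examples where it is non-zero.

\begin{definition}
Let $L$ be a finite flag complex with vertex set $S$. We write $P_L$ for the union of those faces of the cube $[-1,1]^S$ whose set of non-constant coordinates is empty or spans a simplex of $L$.
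\end{definition}

Every vertex of $P_L$ has link $L$. So $P_L$ is a finite non-positively curved cube complex of dimension $\dim L+1$, and in particular is aspherical; see \cite{Dav3}. For a join we have $P_{L\ast L'}=P_L\times P_{L'}$.

The following observation goes back to \cite{BM}.

\begin{lemma} \label{small}
Let $Z$ be a flag triangulation of the Moore space $S^1\cup_d e^2$, where $d>1$. Then $\cd_\Q \pi_1P_Z\leq 2$.
\end{lemma}

\begin{proof}
The universal cover of $P_Z$ is three-dimensional. A locally finite rational $3$-cycle on it determines a rational $2$-cycle in the link of each vertex. But $Z$ has no non-zero rational $2$-cycles. So the third locally finite rational homology group vanishes. This group is the vector space dual of $H^3(\pi_1P_Z;\Q \pi_1P_Z)$.
\end{proof}

Let $v$ be the vertex $(1,\ldots ,1)$ of $P_L$. Collapsing the set of points with some coordinate equal to $-1$ gives a map $\rho \colon P_L\rightarrow \Sigma L$. In positive degrees, it induces the restriction map to local homology,
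\[ H_t(P_L;\Z )\rightarrow H_t(P_L,P_L\backslash \{ v\} ;\Z )\cong \widetilde{H}_t(\Sigma L;\Z ). \]

The next result is a case of theorem 2.10 of \cite{BBCG}, where $\rho$ is the projection from a polyhedral product to the corresponding polyhedral smash product.

\begin{proposition} \label{split}
The map $\rho$ has a right inverse in the stable homotopy category.
\noproof
\end{proposition}

\begin{definition}
Let $B$ be a finite connected complex. A class $x\in H_t(B;\Z )$ has {\em persistent order $d$} if its transfer to every connected finite cover of $B$, including $B$ itself, has order exactly $d$.
\end{definition}

\begin{example} \label{local}
Suppose that $dx=0$, and that the image of $x$ in the local homology group at some point $v$ has order $d$. At a point above $v$ in a finite cover, the transfer of $x$ has the same local class. So $x$ has persistent order $d$. The class $x\times [S^1]\in H_{t+1}(B\times S^1;\Z )$ satisfies the same two conditions.
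\end{example}

\begin{proposition} \label{class}
Let $d>1$ be odd. For every sufficiently large $t$, there is a finite aspherical complex $B$, with fundamental group $\Pi$, and a class $\alpha \in \Omega_t^\fr (B)$, such that:

\begin{itemize}

\item We have $\cd_\Q \Pi \leq t-2$.

\item The symmetric signature of $\alpha$ in $L_t(\Q \Pi )$ is zero.

\item The image of $\alpha$ in $H_t(B;\Z )$ has order $d$, as does its image in the local homology group at some point.

\end{itemize}
\end{proposition}

\begin{proof}
Let $\mathcal M = S^0\cup_d e^1$ be the Moore spectrum. By theorem 1.7 of \cite{Adams}, the Moore spectrum for an odd prime power has a self-map of positive even degree inducing an isomorphism in complex $K$-theory. Taking iterates of a common degree for the prime power factors of $d$, we obtain such a map $\Sigma^e{\mathcal M}\rightarrow {\mathcal M}$.

Let $\mathcal C$ be its cofibre. This finite spectrum has zero complex $K$-theory, its homology is finite of odd order, and its bottom cell generates $H_0({\mathcal C};\Z )=\Z /d$. Choose a finite flag complex $L_1$ and an integer $b$ such that $\Sigma L_1$ is stably equivalent to $\Sigma^b{\mathcal C}$. Put $a=\dim P_{L_1}$, so $a\geq b$.

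Let $L$ be the join of $L_1$ and $k$ copies of the complex $Z$ in lemma \ref{small}. Set $B=P_L=P_{L_1}\times (P_Z)^k$. Then
\[ \cd_\Q \Pi \leq a+2k, \]
and, stably,
\[ \Sigma L\simeq \Sigma L_1\wedge (\Sigma Z)^{\wedge k}\simeq \Sigma^{b+2k}{\mathcal C}\wedge {\mathcal M}^{\wedge k}. \]

Since $d$ is odd, the identity map of $\mathcal M$ has order $d$, and so ${\mathcal M}\wedge {\mathcal M}\simeq {\mathcal M}\vee \Sigma {\mathcal M}$. Thus $\Sigma^{b+2k+j}{\mathcal C}\wedge {\mathcal M}$ is a stable summand of $\Sigma L$ whenever $0\leq j<k$.

Given $t$, choose $j\in \{ a-b+2,\ a-b+3\}$ so that $t-b-j$ is even, and let $k=(t-b-j)/2$. For large $t$ we have $j<k$. Moreover, $a+2k\leq t-2$, which is the first assertion.

The bottom cell of the summand $\Sigma^t{\mathcal C}\wedge {\mathcal M}$ is a stable homotopy class of $\Sigma L$ whose Hurewicz image has order $d$. Let $\alpha$ be its image under the stable map $\Sigma L\rightarrow B$ of proposition \ref{split}, regarded as a framed bordism class. The third assertion follows, as this map is right inverse to $\rho$.

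Finally, the suspension spectrum of $\Sigma L$ is finite, with homology of odd order, so $2$ is invertible on it. By theorem \ref{facts}, its $\LL (\Q )$-homology is its $KO[\frac{1}{2}]$-homology. This is a summand of its complex $K$-homology with $2$ inverted, which is zero because $\mathcal C$ is a smash factor. Hence $\alpha$ maps to zero in $H_t(B;\LL (\Q ))$, and its symmetric signature vanishes by theorem \ref{facts}.
\end{proof}

\begin{corollary} \label{pair}
Let $d>1$ be odd. For every sufficiently large $n$, there is an $n$-dimensional rational Poincar\'e pair $(Y,N)$, with fundamental class $\mu$, such that:

\begin{itemize}

\item The space $Y$ is a finite aspherical complex.

\item The space $N$ is a closed connected stably parallelisable smooth manifold, $\partial \mu =[N]$, and $\pi_1N\rightarrow \pi_1Y$ is an isomorphism.

\item The image of $[N]$ in $H_{n-1}(Y;\Z )$ has persistent order $d$.

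\end{itemize}
\end{corollary}

\begin{proof}
If $n$ is odd, apply theorem \ref{surgery} to the class in proposition \ref{class} with $t=n-1$, and let $Y$ be the mapping cylinder of a simplicial approximation to $N\rightarrow B$. If $n$ is even, multiply the pair of dimension $n-1$ by a circle. In both cases, the last assertion follows from example \ref{local}.
\end{proof}

\section{Reflection}

Fix a pair $(Y,N)$ as in corollary \ref{pair}. Triangulate $N$ by the barycentric subdivision of a smooth triangulation. This is a flag complex; let $S$ be its set of vertices.

Away from its vertices, the cube complex $P_N$ is an $n$-dimensional piecewise linear manifold. It is orientable: orient the cone on $N$ at each vertex according to the product of the coordinates of that vertex. Removing small open cones about the vertices leaves a compact oriented manifold $U_0$, bounded by $2^{|S|}$ copies of $\pm N$.

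\begin{definition}
Let $U$ be the finite complex obtained by gluing a copy of $Y$ to each boundary component of $U_0$. We write $\Gamma =\pi_1U$.
\end{definition}

The space $U$ is the result of the reflection trick of \cite{Dav1}.

\begin{proposition} \label{pd}
The space $U$ is aspherical, and $\Gamma$ is a rational $PD_n$-group. There is a fundamental class $\mu_U$ restricting to $[U_0,\partial U_0]$.
\end{proposition}

\begin{proof}
Gluing $(U_0,\partial U_0)$ to the copies of $(Y,N)$, with fundamental classes $\pm \mu$, shows that $U$ is a rational Poincar\'e complex with such a class.

Asphericity is the usual argument from chapter 11 of \cite{Dav3}, which we recall. Let $\widetilde{N}\subseteq \widetilde{Y}$ be the universal covers, and let $W$ be the right-angled Coxeter group of the flag complex $\widetilde{N}$. Glue copies of $\widetilde{Y}$, indexed by $W$, along the cells of $\widetilde{N}$ dual to its vertices. The resulting space covers $U$.

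Add these copies in order of word length. Each copy after the first meets its predecessors in the union of the cells dual to the vertices of one simplex of $\widetilde{N}$. This union is contractible, as is $\widetilde{Y}$. So the covering space is contractible.
\end{proof}

\begin{lemma} \label{torus}
There is a map $f\colon U\rightarrow T^n$, constant on each copy of $Y$, such that $f_\ast \mu_U=[T^n]$.
\end{lemma}

\begin{proof}
Partition $S$ into sets $S_1,\ldots ,S_n$, where $S_i$ consists of the barycentres of the $(i-1)$-simplices of the original triangulation. A simplex of $N$ has at most one vertex in each $S_i$. So $P_N$ is a subcomplex of $G_1\times \cdots \times G_n$, where $G_i$ is the $1$-skeleton of $[-1,1]^{S_i}$.

Choose an $n$-cube $e_1\times \cdots \times e_n$ of $P_N$. Map $G_i$ to the circle $e_i/\partial e_i$ by collapsing the complement of the open edge $e_i$. The product map $P_N\rightarrow T^n$ takes the chosen open cube homeomorphically onto the top cell, and takes all other cubes into the $(n-1)$-skeleton. After reflecting one circle if necessary, it has degree one. Compose it with the map $U\rightarrow P_N$ that collapses each copy of $Y$ to a vertex.
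\end{proof}

Everything is now in place to compute the index.

\begin{theorem} \label{main}
Let $d>1$ be odd. For every sufficiently large $n$, there is a rational $PD_n$-group $\Gamma$, and a map $f\colon B\Gamma \rightarrow T^n$ of non-zero degree, such that
\[ \iota (\Gamma ',f') = \frac{1}{d} \]
for every subgroup $\Gamma '\leq \Gamma$ of finite index. Here $f'$ is the composite of $f$ with the covering map $B\Gamma '\rightarrow B\Gamma$.
\end{theorem}

\begin{proof}
Take $\Gamma$ and $f$ from proposition \ref{pd} and lemma \ref{torus}. Let $U'\rightarrow U$ be the connected cover corresponding to $\Gamma '$, with $r$ sheets. Let $\mu '$ be the transfer of $\mu_U$. Then $f'_\ast \mu '=r[T^n]$.

Write $U_0'$ for the inverse image of $U_0$, and $Y_1,\ldots ,Y_l$ for the components of the inverse images of the copies of $Y$. Each $Y_w$ is a connected finite cover of $Y$, and meets $U_0'$ in the induced cover $N_w$ of $N$. Since $\pi_1N\rightarrow \pi_1Y$ is surjective, $N_w$ is connected. It follows that $U_0'$ is connected.

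We first find the integral classes. By excision, the homology sequence of the pair $(U',\coprod Y_w)$ contains
\[ H_n(U';\Z )\rightarrow H_n(U_0',\partial U_0';\Z )\rightarrow \bigoplus_w H_{n-1}(Y_w;\Z ). \]
The middle group is infinite cyclic, and its generator maps to $(\pm [N_w])_w$. Each $[N_w]$ is a transfer of $[N]$, and so has order $d$ by corollary \ref{pair}. Hence the first map has image $d\Z$. Rationally, the first map is an isomorphism taking $\mu '$ to the generator. So the image of $H_n(\Gamma ';\Z )$ in $H_n(\Gamma ';\Q )$ is generated by $z=d\mu '$, and
\[ f'_\ast z=dr[T^n]. \]

Next, we compute the signature. The manifold $N_w$ is stably parallelisable and of positive dimension, so it bounds a compact oriented smooth manifold $V_w$. Replace each $Y_w$ in $U'$ by $V_w$. This gives a closed oriented manifold $M$. As $f'$ is constant on each $Y_w$, its restriction to $U_0'$ extends to a map $g\colon M\rightarrow T^n$ that is constant on each $V_w$ and has degree $r$.

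Glue $U'\times [0,1]$ to $M\times [0,1]$ along $U_0'\times \{ 1\}$. The result is a rational Poincar\'e bordism over $T^n$ from $U'\amalg -M$ to the disjoint union of the complexes $Y_w\cup_{N_w}-V_w$. The map to $T^n$ is constant on each of the latter. Their symmetric signatures are therefore induced from the trivial group, and are killed by $s$. By equation (\ref{scale}) and lemma \ref{degree},
\[ s(\sigma (U',z,f')) = s(\sigma (U',\mu ',f')) = s(\sigma (M,[M],g)) = r. \]

Thus $\iota (\Gamma ',f')=r/(dr)=1/d$.
\end{proof}

Combining this theorem with proposition \ref{integer} and example \ref{pione}, we reach the answer to the realisation problem.

\begin{corollary}
For every sufficiently large $n$, there is a torsion-free group $\Gamma$, with finite classifying space, which satisfies $n$-dimensional Poincar\'e duality over $\Q$, and no finite index subgroup of which has a rational model.

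In particular, no finite index subgroup of $\Gamma$ is the fundamental group of a closed topological manifold, or of a closed triangulated rational homology manifold, with rationally acyclic universal cover.
\noproof
\end{corollary}

Finally, the mapping cone of the duality map of $B\Gamma$ is a finite free complex, so a contraction of it over $\Q \Gamma$ involves only finitely many denominators. This gives the following.

\begin{corollary}
There is a positive integer $q$, depending on $\Gamma$, such that the above group satisfies Poincar\'e duality over $\Z [1/q]$. It is not virtually the fundamental group of a closed triangulated $\Z [1/q]$-homology manifold with $\Z [1/q]$-acyclic universal cover.
\noproof
\end{corollary}

\end{document}
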